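\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{openproblem}[theorem]{Open Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sum}{\mathsf{ApproxSum}}
\newcommand{\Freq}{\mathsf{ApproxFreq}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sh}{sh}

\title{Tight Streaming Lower Bounds for Deterministic\\
Approximate Summation in Every Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
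In the \emph{approximate summation} problem, $n$ vectors from the unit ball of a norm on $\R^d$ arrive in a stream, and their sum must be estimated within distance $\eps n$. We prove that for every norm and every constant $0<\eps<1$, the deterministic space complexity with $p\le\log n/\log\log n$ passes is $\Theta(d\log n/p)$ bits. Wang proved the one-pass bound for the $\ell_\infty$ norm. For the $\ell_1$ and Euclidean norms, the best lower bound we know of was $\Omega(d+\log n)$.

The result comes from a theorem about all deterministic algorithms. If an algorithm uses $o(d\log n/p)$ bits, then for almost every $y\in\{0,1\}^d$, changing an $o(1)$ fraction of the bits of the stream $y,y,\dots,y$ makes it give one fixed output. The proof resamples a Gaussian input at all time scales, using optimal transport to preserve the final state.

As consequences, listing the heavy hitters takes $\Omega(k\log(n/k))$ bits even without frequency estimates, which answers a question of Wang, and deterministic rank-$k$ approximation takes $\Omega(dk/\eps)$ words, matching Frequent Directions. We also obtain tight deterministic bounds for frequency moments and a new bound for halfspace range counting.
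\end{abstract}

\tableofcontents

\section{Introduction}

Fix a norm $\|\cdot\|$ on $\R^d$. The problem $\Sum[\|\cdot\|,n,\eps]$ has as input a stream $x_1,\dots,x_n$ with $\|x_t\|\le1$, and asks for a vector within distance $\eps n$ of $x_1+\dots+x_n$. Many streaming tasks have this form for a suitable norm and a suitable set of allowed vectors. Frequency estimation, quantiles, range counting and covariance sketching are examples. All algorithms considered here are deterministic and must be correct on every input, unless we say otherwise.

For constant $\eps$, an answer can be written in $O(d)$ bits. The obvious algorithm spends $O(d\log n)$ bits, that is, one word per dimension. Wang \cite{Wan24} showed that the factor $\log n$ is necessary for the $\ell_\infty$ norm, where each coordinate must be accurate separately. His argument does not cover norms that aggregate the error over coordinates. For the $\ell_1$ and Euclidean norms at constant $\eps$, it combines with a packing argument to give $\Omega(d+\log n)$, and we know of no better bound. We determine the complexity for every norm, and for multiple passes.

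\begin{theorem}{\rm(From Theorems \ref{thm.norm} and \ref{thm.algo})}\label{intro.norm}
Fix $0<\eps<1$. For all sufficiently large $n$, every $d\ge1$ and every norm on $\R^d$, computing $\Sum[\|\cdot\|,n,\eps]$ in $p$ passes requires $\Omega(d\log n/p)$ bits. If $p\le\log n/\log\log n$, then $O(d\log n/p)$ bits suffice. All constants depend only on $\eps$.
\end{theorem}

The estimate $0$ has error at most $n$. So in one pass, improving on it by one percent already costs a word per dimension.

The lower bound follows from a statement that mentions no particular problem. For $x\in([q]^d)^n$ and $y\in[q]^d$, let $\err(x,y)$ be the fraction of pairs $(t,i)\in[n]\times[d]$ with $x_{t,i}\ne y_i$. This is the relative Hamming distance from $x$ to the constant stream $y,\dots,y$.

\begin{theorem}{\rm(See also Corollary \ref{cor.rep})}\label{intro.rep}
For every $q\ge2$ and $0<\eta<1$ there is $c>0$ such that the following holds for all $d$ and all sufficiently large $n$. If a $p$-pass algorithm on $([q]^d)^n$ uses at most $cd\log n/p$ bits, then there are streams $x^y$, one for each $y\in[q]^d$, that all produce the same output and satisfy $\E_y\err(x^y,y)\le\eta$ for uniform $y$.
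\end{theorem}

\subsection{Implications: Lower Bounds for Other Problems}

\subsubsection*{Lower Bound for Listing Heavy Hitters}

On a stream in $[U]^n$, the Misra--Gries algorithm \cite{MG82} finds a list of $k$ items that includes every item of frequency at least $n/k$. It uses $O(k\log(n/k)+k\log(U/k))$ bits. Wang proved this optimal for algorithms that also estimate the frequencies of the listed items, and asked whether the first term is needed for the list alone \cite[Open Problem 7.3]{Wan24}. It is needed, even if the list may be longer by any constant factor.

\begin{theorem}{\rm(See also Theorem \ref{thm.hh})}
For $\min\{n,U\}\gg k\ge2$, finding a list of $O(k)$ items that includes every item of frequency at least $n/k$ requires $\Omega(k\log(n/k)/p)$ bits in $p$ passes.
\end{theorem}

\subsubsection*{Lower Bound for Low-Rank Approximation}

Frequent Directions \cite{GLPW16} is the matrix analogue of Misra--Gries. It reads an $n\times d$ matrix row by row, stores $O(dk/\eps)$ numbers, and finds a $k$-dimensional subspace whose squared Frobenius error is within a factor $1+\eps$ of optimal. Woodruff \cite{Woo14,GLPW16} proved a lower bound of $\Omega(dk/\eps)$ \emph{bits}, even for randomized algorithms, leaving a gap equal to the word size. We close this gap for deterministic algorithms, with the usual words of $\Theta(\log(nd))$ bits.

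\begin{theorem}{\rm(See also Theorem \ref{thm.lra})}
Let $\eps$ be smaller than an absolute constant, $d\ge k/\eps$ and $n\ge d^2$. One-pass $(1+\eps)$-approximate rank-$k$ approximation requires $\Omega((dk/\eps)\log n)$ bits, even for integer entries of magnitude at most $\sqrt d$.
\end{theorem}

\subsubsection*{Lower Bounds for Frequency Vectors and Moments}

Let $f$ be the frequency vector of a stream in $[k]^n$. Storing $f$ takes $O(k\log(n/k))$ bits. The main theorem of \cite{Wan24} says that this is necessary for $\ell_\infty$ error $n/(3(k-1))$, a guarantee that implies $\ell_1$ error at most $2n/3$. We show that much weaker guarantees cost as much.

\begin{theorem}{\rm(See also Theorems \ref{thm.freq} and \ref{thm.moments})}
Let $n\gg k$, with $k$ sufficiently large. Each of the following tasks requires $\Omega(k\log(n/k))$ bits in one pass:
\begin{enumerate}[(1)]
\item estimating $f$ with $\ell_1$ error at most $0.99n$;
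\item estimating $F_r=\sum_i f_i^r$ within any constant factor, for any fixed $r>0$ with $r\ne1$.
\end{enumerate}
\end{theorem}

The earlier deterministic bound for (2) was $\Omega(k)$ \cite{AMS99,CK16}. Part (1) also shows that Misra--Gries uses an essentially optimal number of words in every symmetric norm at once (Corollary \ref{cor.sym}).

\subsubsection*{Lower Bound for Halfspace Range Counting}

A quantile sketch counts the stream points in any half-line up to $\eps n$. In $\R^D$ one asks the same for halfspaces. Offline, a sample of $O(\eps^{-2D/(D+1)})$ points suffices \cite{Mat95}, and any summary needs that many bits \cite{HY14}. A deterministic streaming algorithm needs that many words. The case $D=1$ is the $\Omega(\eps^{-1}\log(\eps n))$ quantile bound of \cite{Wan24}.

\begin{theorem}{\rm(See also Theorem \ref{thm.half})}
Fix $D$, let $\eps$ be sufficiently small, and let $n\gg s=\eps^{-2D/(D+1)}$. Halfspace range counting in $\R^D$ with error $\eps n$ requires $\Omega(s\log(n/s)/p)$ bits in $p$ passes.
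\end{theorem}

\subsection{Model: Multi-pass Branching Programs}

We work with branching programs that scan the input $p$ times in the same order (Definition \ref{def.program}). The program knows its position in the stream, and only the number of its states is restricted. For $p=1$ this is the read-once model of \cite{Wan24}. Lower bounds in this model apply to streaming algorithms regardless of their running time.

\subsection{A Dimension-free Bound for Arbitrary Problems}

The proof has a sharper form, which turns a geometric property of the answers to a problem into a streaming lower bound.

\begin{theorem}{\rm(See also Corollary \ref{cor.lift})}\label{intro.lift}
Consider any problem on $n\ge2$ vectors in $\R^d$ of Euclidean length at most $20\sqrt d$. Suppose that an answer $o$ is correct only if the average of the vectors lies in a set $K_o$. If $m\ge1$ and
\[
\E_{G\sim N(0,I_d)}\dist(G,K_o)^2\ge m\qquad\text{for every answer }o,
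\]
then the problem requires $\Omega(m\log n/p)$ bits in $p$ passes. The constant is absolute.
\end{theorem}

The sets $K_o$ need not be convex. A linear subspace of codimension $m$ has mean squared distance $m$ from $G$. By this measure, a one-pass algorithm with $S$ bits locates the average no better than $O(1+S/\log n)$ linear counters do. For $p=1$ and $n\ge d$ the theorem is tight for every $m\le d$, since $O(m\log n)$ bits suffice to find $m$ coordinates of the average within $0.1$ each.

\subsection{More on Earlier Work}

Deterministic counting with multiplicative error was studied in \cite{ABJ+22}, whose interval labels were developed further in \cite{Wan24}. Our proof uses neither paper.

The idea that different time scales compete for the same memory comes from the coin problem \cite{BGW20}. It was developed for second moment estimation by Braverman and Zamir \cite{BZ25}, and for multiple passes in \cite{BGL+24}. Lemma \ref{lem.info} is an inequality of this kind. The coin problem bounds hold for randomized algorithms, but concern error $O(\sqrt n)$. Our new step is the resampling in Section \ref{sec.resample}, which converts such an inequality into a worst-case error of $\Omega(n)$. It uses Talagrand's transportation inequality \cite{Tal96}. The use of couplings to turn information bounds into distance bounds goes back to Marton \cite{Mar86}.

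Determinism is essential. With free randomness, sampling $O(\eps^{-2})$ positions solves Euclidean summation in $O_\eps(d)$ bits. An intermediate notion is pseudo-determinism, where each input has a canonical answer that is returned with probability $2/3$. For counting the length of a stream it gives no savings \cite{GGS23}.

\begin{openproblem}
Does Theorem \ref{intro.norm} hold for pseudo-deterministic algorithms?
\end{openproblem}

\subsection{Organization}

Section \ref{sec.overview} explains the proof informally, and Section \ref{sec.prelim} contains definitions and cited tools. Section \ref{sec.sync} proves the central theorem and derives Theorems \ref{intro.rep} and \ref{intro.lift}. Section \ref{sec.sum} gives the lower bounds for summation, Section \ref{sec.algo} the algorithms, and Section \ref{sec.imply} the remaining applications.

\section{Proof Overview}\label{sec.overview}

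We describe the argument for one pass and the Euclidean norm.

\subsection{Why Earlier Techniques Fall Short}

Wang labels a state by the bounding box of the sums that reach it, and shows that some box becomes large. Different faces of the box may be touched by different inputs. For example, $\{\pm ne_1,\dots,\pm ne_d\}$ has bounding box $[-n,n]^d$, but its diameter is only a $1/\sqrt d$ fraction of the diameter of that box. We need two inputs that reach the same state and differ substantially in many coordinates at once.

Communication across a few cuts is not enough, since a player can send a rounded partial sum in $O(d)$ bits. Nor can we fix an input distribution on which every small program errs with constant probability, since sampling works. We use a fixed distribution only to find out what the program forgets. The inputs that fool it are then assembled from pieces of different runs.

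\subsection{Shifting the Sum at One Scale}

Let $n=2^J$. For each dyadic interval $u$ of length at least $2$, draw an independent standard Gaussian $G_u\in\R^d$, and add $G_u/\sqrt J$ to every position in the \emph{left half} of $u$. Each input vector then has length about $\sqrt d$.

Whatever the program knows about $G_u$ at the end of $u$, it must have carried through the entire right half of $u$. A typical position is in the right half of $J/2$ intervals, and they all share $S$ bits of memory. So the states at the two ends of a typical interval carry only $O(S/J)$ information about $G_u$.

Fix the states at the ends of all intervals of one length. We may replace the contents of each interval by any other contents connecting the same two states, and the output will not change. By the transportation inequality, the conditional law of $G_u$ can be coupled with a standard Gaussian $\Gamma$ so that $\E\|G_u-\Gamma\|_2^2=O(S/J)$. We use \emph{the same $\Gamma$ for all intervals of this length}. Their contributions used to cancel, and now they line up. The average of the stream moves by about $\Gamma/(2\sqrt J)$.

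\subsection{Shifting the Sum at All Scales}

After this step the stream as a whole is very atypical. However, each interval on its own, together with its end states, has exactly its original distribution. The next step needs nothing more. So we can continue from long intervals to short ones, with a fresh Gaussian $\Gamma_j$ at each scale. In the end the average is close to $(\Gamma_1+\dots+\Gamma_J)/(2\sqrt J)$. This vector has length about $\sqrt d/2$ and is independent of the output.

It remains to add up the coupling errors. The triangle inequality would lose the factor $J$ that we want to gain. We show that errors at different scales are nearly orthogonal, so the total mean squared error is still $O(S/J)$. This is much smaller than $d$ unless $S=\Omega(d\log n)$.

For Theorem \ref{intro.rep} we split each interval into $b$ parts and add $G_u$ to all but the last. For large $b$, almost every individual position then ends up close to the same Gaussian vector.

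\section{Preliminaries}\label{sec.prelim}

We write $\log$ for the base-two logarithm and $\dist$ for Euclidean distance. Mutual information $I(\cdot\,;\cdot)$ is measured in nats.

\subsection{Computation Model: Multi-pass Branching Programs}

\begin{definition}{\bf(Program)}\label{def.program}
A $p$-pass program $P$ of length $n$ and width $w$ over an alphabet $\Sigma$ consists of a start state $s_0\in[w]$, maps $\delta_{i,t}\colon[w]\times\Sigma\to[w]$ for $i\in[p]$ and $t\in[n]$, and an output for each state. On $x\in\Sigma^n$, pass $i$ applies $\delta_{i,1}(\cdot,x_1),\dots,\delta_{i,n}(\cdot,x_n)$ in order. The first pass starts at $s_0$, and each later pass starts where the previous one ended. The output of the final state is $P(x)$. The space of $P$ is $S=\log w$.
\end{definition}

In Theorem \ref{thm.sync} and Corollary \ref{cor.lift}, the transition maps are assumed to be Borel. All other lower bounds use finitely many input symbols and need no such assumption. Our reductions expand each symbol into a string of prescribed length and append fixed padding. This yields a program with the same $p$ and $S$.

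A \emph{configuration} is a tuple in $[w]^p$. A segment of the input, at given positions, \emph{drives} $a$ to $a'$ if for each $i$ the maps of pass $i$ take $a_i$ to $a'_i$ on that segment. Put $\sh(e)=(s_0,e_1,\dots,e_{p-1})$. Induction on the pass number gives the following.

\begin{proposition}\label{prop.run}
An input $x$ drives $\sh(e)$ to $e$ if and only if, for every $i$, pass $i$ of the run on $x$ ends in state $e_i$.
\end{proposition}

The \emph{configuration of a run} at a boundary between positions, or at either end of the input, is the tuple of states held there in the $p$ passes.

\subsection{Problems: Approximate Summation and Frequency Estimation}

\begin{definition}
A program computes $\Sum[\|\cdot\|,n,\eps]$ if $\|P(x)-\sum_tx_t\|\le\eps n$ whenever $x_1,\dots,x_n$ lie in the unit ball. It computes $\Freq[k,n,\eps]$ if $\|P(x)-f\|_1\le\eps n$ for every $x\in[k]^n$, where $f_i=\#\{t:x_t=i\}$.
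\end{definition}

\subsection{Tools: Transportation and Euclidean Quotients}

\begin{lemma}{\bf(Talagrand \cite{Tal96})}\label{lem.tal}
Let $G\sim N(0,I_d)$, and let $Z$ be a random vector with $I(G;Z)<\infty$. There is a Borel function $H$ of $(G,Z)$ such that $H\sim N(0,I_d)$, $H$ is independent of $Z$, and
\[
\E\|G-H\|_2^2\le2I(G;Z).
\]
Consequently, $\E\|\E[G\mid Z]\|_2^2\le2I(G;Z)$.
\end{lemma}

This is the inequality $W_2(\mu,\gamma)^2\le2\,\mathrm{KL}(\mu\|\gamma)$ for the standard Gaussian $\gamma$, applied to the conditional laws of $G$. The coordinatewise monotone coupling achieves it. Explicitly, $H_i=\Phi^{-1}(F_i(G_i))$, where $\Phi$ is the standard normal distribution function and $F_i$ is the distribution function of $G_i$ given $Z,G_1,\dots,G_{i-1}$. The last claim follows from $\E[G\mid Z]=\E[G-H\mid Z]$ and Jensen's inequality.

\begin{lemma}{\bf(Milman \cite{Mil85}, with \cite{FLM77})}\label{lem.qs}
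For every $0<\theta<1$ there is $c_\theta>0$ with the following property. For every $d$-dimensional normed space with unit ball $B$, there are a subspace $E$, an integer $m\ge c_\theta d$ and a linear map $T\colon E\to\R^m$ such that
\[
\theta B_2^m\subseteq T(B\cap E)\subseteq B_2^m,
\]
where $B_2^m$ is the Euclidean unit ball.
\end{lemma}

The quotient-of-subspace theorem \cite{Mil85} gives this for one absolute constant $\theta$. A space at bounded distance from Euclidean space has almost Euclidean subspaces of proportional dimension \cite{FLM77}. Restricting $T$ to the preimage of such a subspace gives every $\theta<1$.

\section{The Synchronization Theorem}\label{sec.sync}

All our lower bounds follow from the next theorem. We identify the positions of a stream of length $b^J$ with the strings $t\in[b]^J$ in lexicographic order.

\begin{theorem}{\bf(Synchronization)}\label{thm.sync}
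Let $b\ge2$ and $J\ge1$. Let $P$ be a $p$-pass program of length $n=b^J$ and space $S$ over $\R^d$. On one probability space there are independent $\Gamma_1,\dots,\Gamma_J\sim N(0,I_d)$ and a random input $X'$ such that:
\begin{enumerate}[(1)]
\item $P(X')$ is independent of $(\Gamma_1,\dots,\Gamma_J)$;
\item with $\widetilde X_t=J^{-1/2}\sum_{j:\,t_j<b}\Gamma_j$,
\[
\frac1n\sum_t\E\|X'_t-\widetilde X_t\|_2^2\le\frac{10\,bpS}{J}.
\]
\end{enumerate}
\end{theorem}

\subsection{Block Labeling}

A \emph{node} is a string $u$ over $[b]$ of length $|u|\le J$. It is \emph{internal} if $|u|<J$. The root is the empty string $\varnothing$. The \emph{block} of $u$ is the interval of positions with prefix $u$. We say that $u$ \emph{covers} $v$, written $u\lhd v$, if $v$ has a prefix $ui$ with $i<b$.

\begin{definition}{\bf(Random Input and Block Labels)}
Draw independent $G_u\sim N(0,I_d)$ for the internal nodes $u$. For nodes $v$ and positions $t$, put
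\[
B_v=\sum_{u\lhd v}G_u,\qquad X_t=B_t/\sqrt J.
\]
Run $P$ on $X$. Let $\alpha_u$ and $\beta_u$ be the configurations just before and just after the block of $u$. The \emph{label} of $u$ is $Z_u=(B_u,\alpha_u,\beta_u)$. The \emph{split} of an internal node $u$ is $C_u=(G_u,\mu_1,\dots,\mu_{b-1})$, where $\mu_i=\beta_{ui}$.
\end{definition}

The label and split of $u$ determine the labels of its children. With $\mu_0=\alpha_u$ and $\mu_b=\beta_u$,
\begin{equation}\label{eq.child}
Z_{ui}=\bigl(B_u+\mathbf 1[i<b]\,G_u,\ \mu_{i-1},\ \mu_i\bigr),\qquad i\in[b].
\end{equation}

\begin{proposition}{\bf(Properties of Block Labels)}\label{prop.markov}
Let $v$ be internal. Let $\In_v$ be the family of all $G_u$ such that $v$ is a prefix of $u$, including $u=v$. Let $\Out_v$ be the family of the remaining Gaussians. Then:
\begin{enumerate}[(1)]
\item $\In_v$ and $\Out_v$ are independent given $Z_v$;
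\item $C_v$ is a function of $(Z_v,\In_v)$;
\item for every proper prefix $u$ of $v$, both $Z_u$ and $C_u$ are functions of $(Z_v,\Out_v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The input inside the block of $v$ is a function of $(B_v,\In_v)$. The input outside it, and $B_v$ itself, are functions of $\Out_v$. In particular, $\In_v$ and $\Out_v$ are independent given $B_v$.

By Proposition \ref{prop.run}, $(\alpha_v,\beta_v)=(a,a')$ holds exactly when both of the following hold.
\begin{enumerate}[(i)]
\item The input in the block drives $a$ to $a'$.
\item The input before the block drives $\sh(e)$ to $a$, where $e$ is the configuration to which the input after the block drives $a'$.
\end{enumerate}
Given $B_v$, condition (i) concerns only $\In_v$ and condition (ii) only $\Out_v$. Conditioning on both preserves independence. This proves (1).

The configurations inside the block are found by simulating from $\alpha_v$, which proves (2). Those after the block are found by simulating from $\beta_v$. This gives $\beta_\varnothing$, hence $\alpha_\varnothing=\sh(\beta_\varnothing)$, and hence the configurations before the block. If $u$ is a proper prefix of $v$, then $Z_u$ and $C_u$ involve only Gaussians in $\Out_v$, and no boundary strictly inside the block of $v$. This proves (3).
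\end{proof}

\subsection{The Information Bound}

For an internal node $u$, let $L_u$ be the family consisting of $G_u$ and all $G_v$ with $u\lhd v$. It affects only the positions covered by $u$. Put $I_u=I(L_u;Z_u)$.

\begin{lemma}{\bf(All Scales Share the Memory)}\label{lem.info}
We have $\displaystyle\sum_{u\ \mathrm{internal}}b^{-|u|}I_u\le2bpS$.
\end{lemma}

\begin{proof}
Fix a position $t$. Let $u_1,\dots,u_r$ be the nodes $u$ for which $ub$ is a prefix of $t$, in order of increasing length. The families $L_{u_1},\dots,L_{u_r}$ are disjoint, because for $j>i$ every node occurring in $L_{u_j}$ has prefix $u_ib$. Each $L_{u_i}$ affects only positions that lie in the block of $u_i$ and precede $t$. Let $R$ be the family of all other Gaussians, and let $M=(\alpha_\varnothing,\alpha_t)$.

We claim that $Z_{u_i}$ is a function of $(M,R,L_{u_1},\dots,L_{u_{i-1}})$.
\begin{itemize}
\item A node that covers $u_i$ also covers $t$, so its Gaussian is in $R$. Thus $R$ determines $B_{u_i}$.
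\item The families $L_{u_j}$ with $j\ge i$ do not affect the input before the block of $u_i$. Simulating that input from $\alpha_\varnothing$ gives $\alpha_{u_i}$.
\item The input from position $t$ onward is a function of $R$. Simulating it from $\alpha_t$ gives $\beta_{u_i}$.
\end{itemize}
By data processing and the independence of the Gaussians,
\[
I_{u_i}\le I(L_{u_i};M,R,L_{u_1},\dots,L_{u_{i-1}})=I(L_{u_i};M\mid R,L_{u_1},\dots,L_{u_{i-1}}).
\]
The variable $M$ takes at most $w^{2p}$ values. So the chain rule gives $\sum_iI_{u_i}\le2p\ln w\le2pS$. Now average over $t$. For each internal $u$, the string $ub$ is a prefix of a $b^{-|u|-1}$ fraction of the positions.
\end{proof}

\subsection{Synchronized Resampling}\label{sec.resample}

For each internal $u$, Lemma \ref{lem.tal} gives a standard Gaussian $H_u$ that is a function of $(G_u,Z_u)$, is independent of $Z_u$, and satisfies
\begin{equation}\label{eq.local}
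\E\|G_u-H_u\|_2^2\le2I(G_u;Z_u)\le2I_u.
\end{equation}
Let $\kappa_u(\cdot\mid z,h)$ be a regular conditional law of $C_u$ given $(Z_u,H_u)=(z,h)$.

\begin{definition}{\bf(Resampled Input)}
Draw $Z'_\varnothing$ with the law of $Z_\varnothing$. Independently, draw independent standard Gaussians $\Gamma_1,\dots,\Gamma_J$. Process the internal nodes in order of increasing length. At $u$, use fresh randomness to draw
\[
C'_u\sim\kappa_u(\cdot\mid Z'_u,\Gamma_{|u|+1}),
\]
and define the labels $Z'_{ui}$ from $Z'_u$ and $C'_u$ by rule \eqref{eq.child}. Primes also mark the components of these labels and splits. Finally, put $X'_t=B'_t/\sqrt J$.
\end{definition}

All nodes of one length use the same Gaussian. This changes the joint law of different branches of the tree. It does not change the law of any single branch.

\begin{lemma}{\bf(Each Branch Keeps its Law)}\label{lem.branch}
For every node $v$, the tuples
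\[
\bigl(Z_\varnothing,(H_u,C_u)_u\bigr)\qquad\text{and}\qquad\bigl(Z'_\varnothing,(\Gamma_{|u|+1},C'_u)_u\bigr),
\]
where $u$ ranges over the proper prefixes of $v$, have the same law.
\end{lemma}

\begin{proof}
Call these tuples the old and new histories of $v$. They determine $Z_v$ and $Z'_v$, respectively, by the same rule \eqref{eq.child}. We use induction on $|v|$. The claim holds at the root by definition.

Passing from $v$ to a child appends $(H_v,C_v)$ to the old history. By Proposition \ref{prop.markov}, this pair is a function of $(Z_v,\In_v)$, the history of $v$ is a function of $(Z_v,\Out_v)$, and the two are independent given $Z_v$. So, given the old history, $H_v$ is a standard Gaussian and $C_v$ is then drawn from $\kappa_v(\cdot\mid Z_v,H_v)$. The new history is extended in exactly this way, because $\Gamma_{|v|+1}$ is independent of it.
\end{proof}

\subsection{Proof of Theorem \ref{thm.sync}}

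\begin{proof}
(1): By Lemma \ref{lem.branch}, $Z'_t$ has the law of $Z_t$ for every position $t$. Hence, almost surely, the symbol $X'_t$ at position $t$ drives $\alpha'_t$ to $\beta'_t$. By \eqref{eq.child}, the end configuration of each position is the start configuration of the next. The first position starts at $\alpha'_\varnothing$ and the last ends at $\beta'_\varnothing$. So $X'$ drives $\alpha'_\varnothing$ to $\beta'_\varnothing$. Also $\alpha'_\varnothing=\sh(\beta'_\varnothing)$ almost surely. By Proposition \ref{prop.run}, the final state of $P$ on $X'$ is the last entry of $\beta'_\varnothing$. Thus $P(X')$ is a function of $Z'_\varnothing$, which is independent of $(\Gamma_1,\dots,\Gamma_J)$.

(2): Below, $u$ and $v$ range over internal nodes. Put $D_u=G'_u-\Gamma_{|u|+1}$, so that
\[
\sqrt J\,(X'_t-\widetilde X_t)=\sum_{u\lhd t}D_u.
\]
A node $u$ covers a $(1-1/b)b^{-|u|}$ fraction of the positions. Two distinct nodes cover a common position only if one covers the other. If $u\lhd v$, their common positions are exactly those covered by $v$. Expanding the square therefore gives
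\begin{equation}\label{eq.expand}
\frac Jn\sum_t\E\|X'_t-\widetilde X_t\|_2^2=\Bigl(1-\frac1b\Bigr)\sum_ub^{-|u|}A_u,
\end{equation}
where
\[
A_u=\E\|D_u\|_2^2+2\sum_{v:\,u\lhd v}b^{|u|-|v|}\,\E\langle D_u,D_v\rangle.
\]

Let $u\lhd v$. The Gaussian $\Gamma_{|v|+1}$ is independent of $D_u$. Using this and then Lemma \ref{lem.branch} at a child of $v$, we get
\[
\E\langle D_u,D_v\rangle=\E\langle D_u,G'_v\rangle=\E\langle G_u-H_u,G_v\rangle.
\]
Likewise, $D_u$ has the law of $G_u-H_u$. So $A_u$ can be computed in the original experiment:
\[
A_u=\E\|G_u-H_u\|_2^2+2\,\E\langle G_u-H_u,W_u\rangle,\qquad W_u=\sum_{v:\,u\lhd v}b^{|u|-|v|}G_v.
\]
The vector $W_u$ is a centered Gaussian with covariance $\sigma^2I_d$, where
\[
\sigma^2\le\sum_{i\ge1}(b-1)b^{i-1}b^{-2i}=\frac1b\le\frac12.
\]
It is independent of $G_u$, and both are functions of $L_u$. Hence
\[
I(W_u;G_u,Z_u)=I(W_u;Z_u\mid G_u)\le I_u.
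\]
The last part of Lemma \ref{lem.tal}, applied to $W_u/\sigma$, gives
\[
\E\bigl\|\E[W_u\mid G_u,Z_u]\bigr\|_2^2\le2\sigma^2I_u\le I_u.
\]
(If $\sigma=0$ this is trivial.) Since $G_u-H_u$ is a function of $(G_u,Z_u)$, we may replace $W_u$ by this conditional expectation in the formula for $A_u$. By \eqref{eq.local} and Cauchy--Schwarz,
\[
A_u\le2I_u+2\sqrt{2I_u}\sqrt{I_u}\le5I_u.
\]
By Lemma \ref{lem.info}, the right side of \eqref{eq.expand} is at most $10bpS$.
\end{proof}

\subsection{Corollaries for Discrete and Continuous Inputs}

\begin{corollary}\label{cor.rep}
For every integer $q\ge2$ and every $0<\eta<1$ there are $c>0$ and $n_0$ with the following property. Let $P$ be a $p$-pass program of length $n\ge n_0$ over $[q]^d$, with $pS\le cd\log n$. Then there are inputs $(x^y)_{y\in[q]^d}$, all with the same output, such that $\E_y\err(x^y,y)\le\eta$ for uniform $y$.
\end{corollary}

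\begin{corollary}\label{cor.lift}
Let $P$ be a $p$-pass program of length $n\ge2$ over the Euclidean ball of radius $20\sqrt d$ in $\R^d$. For an output $o$, let $K_o$ be the set of averages of the inputs that produce $o$. Then for some $o$,
\[
\E_{G\sim N(0,I_d)}\dist(G,K_o)^2\le\frac{1280\,pS}{\log n}+e^{-d}.
\]
\end{corollary}

In both proofs we put $Y=J^{-1/2}(\Gamma_1+\dots+\Gamma_J)\sim N(0,I_d)$, and write $\E_t$ for the average over $t\in[b]^J$. The definition of $\widetilde X$ gives
\begin{equation}\label{eq.Y}
\E_t\widetilde X_t=(1-1/b)\,Y,\qquad \E_t\,\E\|\widetilde X_t-Y\|_2^2=d/b.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor.rep}]
Set
\[
s=\frac{\eta}{8q},\qquad b=\Bigl\lceil\frac{16}{\eta s^2}\Bigr\rceil,\qquad n_0=b,\qquad c=\frac{\eta s^2}{160\,b\log b}.
\]
Let $J=\lfloor\log_bn\rfloor\ge\log n/(2\log b)$. Cut $[n]$ into $b^J$ intervals, each of length at most $2n/b^J$. Cut $\R$ into $q$ intervals of equal standard Gaussian measure. Let $\phi\colon\R^d\to[q]^d$ return the interval of each coordinate.

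Apply Theorem \ref{thm.sync} to the program that, on reading $X_t$, feeds $\phi(X_t)$ to $P$ throughout the $t$-th interval of positions. Let $x$ be the input of $P$ produced from $X'$. The vector $y=\phi(Y)$ is uniform and independent of $P(x)$. By \eqref{eq.Y},
\[
\frac1d\,\E_t\,\E\|X'_t-Y\|_2^2\le\frac2b+\frac{20\,bpS}{dJ}\le\frac{\eta s^2}8+\frac{\eta s^2}4.
\]
If $\phi(X'_t)_i\ne y_i$, then either $|X'_{t,i}-Y_i|\ge s$, or $Y_i$ is within $s$ of one of the $q-1$ cut points. The second event has probability at most $qs$. Markov's inequality, with a factor $2$ for the unequal interval lengths, gives
\[
\E\err(x,y)\le2\Bigl(qs+\frac\eta8+\frac\eta4\Bigr)=\eta.
\]
Choose an output $o$ of positive probability with $\E[\err(x,y)\mid P(x)=o]\le\eta$. Under this conditioning $y$ is still uniform. Take $x^y$ to minimize $\err(\cdot,y)$ among the inputs with output $o$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.lift}]
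Take $b=2$, $J=\lfloor\log n\rfloor\ge\frac12\log n$ and $\lambda=2n/2^J\le4$. Let $\pi$ be the nearest-point projection onto the ball, which is $1$-Lipschitz. Apply Theorem \ref{thm.sync} to the program that feeds $P$ the $2^J$ vectors $\pi(\lambda X_t)$ followed by zeros. Let $\bar x$ be the average of the input produced from $X'$.

By \eqref{eq.Y}, $\frac1n\sum_t\lambda\widetilde X_t=Y$. Therefore
\[
\|\bar x-Y\|_2\le\E_t\Bigl[\lambda\|X'_t-\widetilde X_t\|_2+\|\pi(\lambda\widetilde X_t)-\lambda\widetilde X_t\|_2\Bigr].
\]
Each $\lambda\widetilde X_t$ is distributed as $\sigma G$ for some $\sigma\le4$. So
\[
\E\|\bar x-Y\|_2^2\le32\cdot\frac{20\,pS}J+32\,\E\bigl(\|G\|_2-5\sqrt d\bigr)_+^2.
\]
Gaussian concentration gives $\Pr[\|G\|_2\ge\sqrt d+r]\le e^{-r^2/2}$. The last term is thus at most $32\int_0^\infty2re^{-8d-r^2/2}\,dr=64e^{-8d}\le e^{-d}$. Condition on an output that minimizes the conditional expectation of $\|\bar x-Y\|_2^2$. By independence, $Y$ remains a standard Gaussian.
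\end{proof}

\section{Lower Bound for Approximate Summation}\label{sec.sum}

\subsection{Arbitrary Norms}

\begin{theorem}\label{thm.norm}
Fix $0<\eps<1$, and let $n$ be sufficiently large in terms of $\eps$. For every norm on $\R^d$, a $p$-pass program for $\Sum[\|\cdot\|,n,\eps]$ has $pS=\Omega_\eps(d\log n)$.
\end{theorem}

\begin{proof}
Choose $\theta<1$ and $\eta>0$ with $\theta(1-2\eta)>\eps$. Take $E$, $m$ and $T$ from Lemma \ref{lem.qs}. For each $z\in\{\pm1\}^m$, fix $v(z)\in E$ with $\|v(z)\|\le1$ and $Tv(z)=\theta z/\sqrt m$. Feeding $v(z)$ for the symbol $z$ gives a program over $\{\pm1\}^m$.

Suppose $pS\le cm\log n$, and take the inputs $x^y$ from Corollary \ref{cor.rep}. Let $\bar x^y\in[-1,1]^m$ be the average of $x^y$. Since $x^y$ and $x^{-y}$ have the same output, the corresponding sums in $E$ are within $2\eps n$ of each other. Applying $T$, and then taking the inner product with the unit vector $y/\sqrt m$, gives
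\[
2\eps\ge\frac\theta m\langle\bar x^y-\bar x^{-y},y\rangle=2\theta\bigl(1-\err(x^y,y)-\err(x^{-y},-y)\bigr).
\]
Averaging over $y$ gives $\eps\ge\theta(1-2\eta)$, a contradiction.
\end{proof}

\subsection{Frequency Vectors}

The following \emph{item encoding} is used several times. A symbol $z\in[q]^d$ is written as the $d$ items $(1,z_1),\dots,(d,z_d)$ from the universe $[d]\times[q]$.

\begin{theorem}\label{thm.freq}
Fix $0<\eps<1$. Let $k\ge2$, and let $n/k$ be sufficiently large in terms of $\eps$. A $p$-pass program for $\Freq[k,n,\eps]$ has $pS=\Omega_\eps(k\log(n/k))$.
\end{theorem}

\begin{proof}
Let $q=2$, $d=\lfloor k/2\rfloor$, $N=\lfloor n/d\rfloor$ and $\eta=(1-\eps)/4$. Encode $N$ symbols as items, and pad to length $n$ in a fixed way. Suppose $pS\le cd\log N$, and apply Corollary \ref{cor.rep}. Let $f^y$ be the frequency vector produced by $x^y$, and let $y'$ be the coordinatewise complement of $y$. Since the outputs agree,
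\[
2\eps n\ge\|f^y-f^{y'}\|_1\ge2dN\bigl(1-\err(x^y,y)-\err(x^{y'},y')\bigr).
\]
Averaging gives $\eps n\ge dN(1+\eps)/2$. This is false for large $N$, because $n<d(N+1)$.
\end{proof}

A norm on $\R^U$ is \emph{symmetric} if it is invariant under permuting coordinates and changing their signs. Let $\rho_k$ be the norm of the uniform distribution on $k\le U$ items. The error vector of Misra--Gries with $k$ counters has entries in $[0,n/k]$ that sum to at most $n$. It is therefore a convex combination of vectors $(n/k)\mathbf 1_T$ with $|T|\le k$, and has norm at most $\rho_kn$.

\begin{corollary}\label{cor.sym}
Under the hypotheses of Theorem \ref{thm.freq}, estimating the frequency vector within $\eps\rho_kn$ in any symmetric norm requires $pS=\Omega_\eps(k\log(n/k))$.
\end{corollary}

\begin{proof}
Given $z\in\R^U$, make its first $k$ coordinates nonnegative. Then average over permutations of these coordinates and over signs of the others. This shows $\|z\|\ge\rho_k\sum_{i\le k}|z_i|$. So on inputs from $[k]^n$, the first $k$ coordinates of the estimate solve $\Freq[k,n,\eps]$.
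\end{proof}

\section{Algorithms for Approximate Summation}\label{sec.algo}

\subsection{A Matching Multi-pass Algorithm}

The algorithm computes one residue of the sum in each pass and combines the residues approximately. For scalars this use of Chinese remaindering is known, see \cite{ST97}. To handle a general norm we use a theorem of Rogers \cite{Rog50}: every norm on $\R^d$ has a lattice $\mathcal L$ whose nonzero vectors have norm at least $1$ and whose covering radius is at most $3/2$.

\begin{theorem}\label{thm.algo}
For every norm on $\R^d$, all $n,p\ge1$ and $0<\eps<1$, some $p$-pass program computes $\Sum[\|\cdot\|,n,\eps]$ in space $O(d\log n/p+d\log(2p/\eps))$.
\end{theorem}

\begin{proof}
Let $K=\lceil4/\eps\rceil$ and $M=\lceil96p/\eps\rceil$. Round $Kx_t$ to a nearest point $z_t\in\mathcal L$, and put $z=\sum_tz_t$. Then $\|z/K-\sum_tx_t\|\le\eps n/2$ and $\|z\|\le3Kn$.

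Let $q_1,\dots,q_p$ be the first $p$ primes that are at least $(12Kn)^{1/p}$, and let $Q$ be their product. Chebyshev's estimates give $\log q_i=O(\log(12Kn)/p+\log(2p))$. Put
\[
\theta=\frac{\lfloor Q/(12Kn)\rfloor}{Q}\in\Bigl[\frac1{24Kn},\frac1{12Kn}\Bigr].
\]
Since the $q_i$ are coprime, $\theta=\sum_ic_i/q_i$ for some integers $c_i$.

Pass $i$ computes $z$ modulo $q_i\mathcal L$, using $q_i^d$ states. This determines $c_iz/q_i$ modulo $\mathcal L$. At the end of the pass, round this point to $\frac1M\mathcal L$, with error at most $2/M$. Add the result to an accumulator in $(\frac1M\mathcal L)/\mathcal L$, which has $M^d$ elements.

After the last pass, the accumulator holds $\theta z+e$ modulo $\mathcal L$, where $\|e\|\le2p/M<1/4$. Since $\|\theta z\|\le1/4$, the vector $\theta z+e$ is the unique representative of norm less than $1/2$. Output it divided by $\theta K$. The additional error is at most $48pn/M\le\eps n/2$. The width is $(M\max_iq_i)^d$.
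\end{proof}

\subsection{The Exponent Can Be Smaller than the Dimension}

Our one-pass width bounds have the form $n^{\Omega(d)}$. The other open problem of Wang \cite[Open Problem 1.8]{Wan24} asks whether $d$ parallel counters with error $n/3$ need width $\Omega(n)^d$. A simple algorithm shows that they do not when $d\ge2$.

\begin{proposition}
For $n\ge8$, the sum of $n$ vectors in $\{0,1\}^d$ can be estimated with $\ell_\infty$ error $n/3$ in one pass and width $O(n)^{\lceil d/2\rceil}$.
\end{proposition}

\begin{proof}
Count $\lceil d/2\rceil$ coordinates exactly during the first half of the stream, then round the counts to multiples of $n/10$. Count the other coordinates exactly during the second half. For each coordinate, estimate the contribution of the ignored part by half its length. The error is at most $(n+1)/4+n/20\le n/3$.
\end{proof}

\section{Implications for Other Streaming Problems}\label{sec.imply}

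\subsection{Lower Bound for Listing Heavy Hitters}

\begin{theorem}\label{thm.hh}
Fix an integer $\lambda\ge1$. Let $k\ge2$ and $U\ge4\lambda k$, and let $n/k$ be sufficiently large in terms of $\lambda$. Suppose a $p$-pass program on $[U]^n$ always outputs a list of at most $\lambda k$ items that includes every item of frequency at least $n/k$. Then $pS=\Omega_\lambda(k\log(n/k))$.
\end{theorem}

\begin{proof}
Let $q=7\lambda$, $d=\lfloor k/2\rfloor\ge k/3$, $N=\lfloor n/d\rfloor\ge2$ and $\eta=1/8$. Since $qd\le U$, we can encode $N$ symbols of $[q]^d$ as items and pad to length $n$. Suppose $pS\le cd\log N$. Corollary \ref{cor.rep} gives inputs $x^y$ that all produce one list $L$.

Call $i\in[d]$ \emph{good for $y$} if $x^y_{t,i}=y_i$ for at least $3N/4$ values of $t$. By Markov's inequality, the expected number of good coordinates is at least $d/2$. If $i$ is good, the item $(i,y_i)$ has frequency at least
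\[
\frac{3N}4\ge\frac{N+1}2>\frac n{2d}\ge\frac nk,
\]
so it belongs to $L$. But for uniform $y$, the expected number of $i$ with $(i,y_i)\in L$ is at most $|L|/q\le k/7\le3d/7$. This is a contradiction.
\end{proof}

The $\Omega(k\log(U/k))$ bound of \cite[Theorem 7.2]{Wan24} counts the possible lists and does not use frequency estimates. Together with Theorem \ref{thm.hh}, it shows that Misra--Gries is optimal for the listing problem.

\subsection{Lower Bound for Low-Rank Approximation}

\begin{definition}
In $\mathsf{LowRank}[n,d,k,\eps]$, the rows of a matrix $A\in\mathbb Z^{n\times d}$ with entries of magnitude at most $\sqrt d$ arrive one at a time. The output is an orthogonal projection $\Pi$ of rank $k$ such that $\|A-A\Pi\|_F^2$ is at most $1+\eps$ times its minimum over all such projections.
\end{definition}

\begin{theorem}\label{thm.lra}
There are absolute constants $\eps_0,C_0>0$ such that for $\eps\le\eps_0$, $d\ge k/\eps$ and $n\ge C_0k/\eps$, a one-pass program for $\mathsf{LowRank}[n,d,k,\eps]$ has
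\[
S=\Omega\Bigl(\frac{dk}\eps\log\frac{\eps n}k\Bigr).
\]
\end{theorem}

As in \cite{Woo14}, we read off $k$ rows of a hidden matrix by making $k$ coordinate directions heavy.

\begin{proof}
We will choose a large absolute integer $\Lambda$, and then $\eps_0\le1/8$. Let $m\ge d/8$ be the largest perfect square not exceeding $d/2$. Put $\ell=k\lfloor\eps_0/\eps\rfloor\le m$ and $N=\lfloor n/((1+\Lambda)\ell)\rfloor$.

Call $z\in\{\pm1\}^{\ell\times m}$ \emph{tame} if $\|z\|_{\rm op}\le K\sqrt m$. For a large absolute constant $K$, at least $99\%$ of sign matrices are tame \cite[Theorem 4.4.5]{Ver18}. Let $\psi(z)$ be a tame matrix nearest to $z$ in Hamming distance. Encode the symbol $z$ as the $\ell$ rows of the $\ell\times d$ matrix $[\sqrt m\,I_\ell\ \ \psi(z)\ \ 0]$.

Let $A_0$ encode the symbols $x_1,\dots,x_N$, and put $C=A_0^{\mathsf T}A_0/(mN)$. Then $C\succeq0$, $\tr C=2\ell$ and $\|C\|_{\rm op}\le\kappa:=1+K^2$. The block of $C$ in rows $1,\dots,\ell$ and columns $\ell+1,\dots,\ell+m$ is
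\[
M=\frac1{N\sqrt m}\sum_t\psi(x_t).
\]

\emph{The state after $A_0$ determines a matrix $\widehat M$ with $\|\widehat M-M\|_F\le0.1\sqrt\ell$.}
Split $[\ell]$ into groups of size $k$. Fix one group, let $E$ be the coordinate projection onto it, and put $E^\perp=I-E$. Continue the run with $\Lambda N$ copies of $\sqrt m\,e_i$ for each $i$ in the group, followed by zero rows. The normalized Gram matrix becomes $C'=C+\Lambda E$. Its $k$-th largest eigenvalue is at least $\Lambda$, and the next is at most $\kappa<\Lambda$.

Let $\Pi^*$ project onto the top $k$ eigenvectors of $C'$. Every orthogonal projection $Q$ of rank $k$ satisfies
\begin{equation}\label{eq.gap}
\tr\bigl((\Pi^*-Q)C'\bigr)\ge\frac{\Lambda-\kappa}2\,\|Q-\Pi^*\|_F^2,
\end{equation}
because in an eigenbasis of $C'$ we have $\sum_{i\le k}(1-Q_{ii})=\sum_{i>k}Q_{ii}=\frac12\|Q-\Pi^*\|_F^2$. If $Q$ is the output $\Pi$, the left side of \eqref{eq.gap} is at most $\eps\tr(E^\perp C')\le2\eps\ell\le2\eps_0k$. If $Q=E$, it is at most $\tr(\Pi^*C)\le\kappa k$.

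Since $\Pi^*$ commutes with $C'$,
\[
\Lambda E\Pi^*E^\perp=E(\Pi^*C-C\Pi^*)E^\perp.
\]
Replacing $\Pi^*$ by $E$ on the right turns it into $ECE^\perp$. Hence
\begin{align*}
\|\Lambda E\Pi E^\perp-ECE^\perp\|_F
&\le\Lambda\|\Pi-\Pi^*\|_F+2\kappa\|E-\Pi^*\|_F\\
&\le\Lambda\sqrt{\frac{4\eps_0k}{\Lambda-\kappa}}+2\kappa\sqrt{\frac{2\kappa k}{\Lambda-\kappa}}\le0.1\sqrt k,
\end{align*}
for $\Lambda$ large and then $\eps_0$ small. The matrix $ECE^\perp$ contains the $k$ rows of $M$ in this group. Running one such continuation for each group, always from the same state, gives $\widehat M$.

\emph{This requires the claimed space.}
Regard $\widehat M$ as the output of a program of length $N$ over $\{\pm1\}^{\ell\times m}$. Suppose $S\le c\ell m\log N$, and apply Corollary \ref{cor.rep} with $\eta=10^{-3}$. More than half of all $y$ are tame and satisfy $\err(x^y,y)\le0.01$. For such $y$, the matrix $\psi(x^y_t)$ differs from $y$ in at most twice as many entries as $x^y_t$ does. By convexity, $\|M-y/\sqrt m\|_F^2\le0.08\,\ell$, and so $\|\widehat M-y/\sqrt m\|_F\le0.4\sqrt\ell$. This holds for both members of some pair $y,-y$, with the same $\widehat M$. But $y/\sqrt m$ and $-y/\sqrt m$ are at distance $2\sqrt\ell$, a contradiction.

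Finally, $\ell m=\Omega(dk/\eps)$ and $N=\Omega(\eps n/k)$.
\end{proof}

\subsection{Lower Bound for Frequency Moments}

\begin{theorem}\label{thm.moments}
Fix $r>0$ with $r\ne1$, and fix $a\ge1$. Let $k$ and $n/k$ be sufficiently large in terms of $r$ and $a$. A one-pass program on $[k]^n$ whose output always lies in $[F_r/a,\,aF_r]$ has $S=\Omega_{r,a}(k\log(n/k))$.
\end{theorem}

\begin{proof}
Choose an integer $q$ with $q^{|r-1|}>4a^2$. Put $d=\lfloor k/q\rfloor$ and $N=\lfloor n/(qd)\rfloor$, and let $\eta$ be a small constant. The stream has $q$ phases, each encoding $N$ symbols of $[q]^d$ as items. It is padded with fewer than $qd$ fixed, distinct items of $[d]\times[q]$.

Suppose $S\le cd\log N$. Apply Corollary \ref{cor.rep} to the first phase, treating its final state as the output. Apply it to the second phase started from that common state, and so on. We obtain inputs $x^{y,j}$ for $j\in[q]$ such that all concatenations $x^{y_1,1}\cdots x^{y_q,q}$ give the same output.

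Consider two choices: $y_j=y$ for all $j$, and $y_j=y+(j,\dots,j)$ modulo $q$. For each choice, some $y$ makes the average error over the phases at most $\eta$. Let $g\in[0,2]^{qd}$ be the resulting frequency vector divided by $qN$. It is within $\ell_1$ distance $(2\eta+1/N)d$ of an ideal vector $g^*$. For the first choice, $g^*$ has $d$ ones and is zero elsewhere. For the second, all its entries are $1/q$. The two values of $\frac1d\sum_i(g_i^*)^r$ are $1$ and $q^{1-r}$.

For every $\tau>0$ there is $C_\tau$ with $|s^r-t^r|\le\tau+C_\tau|s-t|$ on $[0,2]$. So for small $\eta$ and large $N$, in both cases $\frac1d\sum_ig_i^r$ is within a factor $2$ of its ideal value. The moments of the two streams then differ by a factor greater than $a^2$, and no single output is valid for both.
\end{proof}

\subsection{Lower Bound for Halfspace Range Counting}

\begin{theorem}\label{thm.half}
Fix $D\ge1$ and put $s=\eps^{-2D/(D+1)}$. Let $1/\eps$ and $n/s$ be sufficiently large in terms of $D$. Suppose that a $p$-pass program reads $n$ points of $[0,1]^D$, and that its final state determines the number of points in every halfspace up to $\eps n$. Then $pS=\Omega_D(s\log(n/s))$.
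\end{theorem}

\begin{proof}
Constants in this proof depend on $D$. Restrict the stream to the grid $\{1/g,2/g,\dots,1\}^D$, with points $v_1,\dots,v_k$, where $k=g^D$. For $z\in\R^k$ and a halfspace $h$, put $z(h)=\sum_{v_i\in h}z_i$. We use Alexander's discrepancy bound \cite{Ale90}: if $\sum_iz_i=0$, then
\begin{equation}\label{eq.disc}
\max_h|z(h)|=\Omega\bigl(g^{-1/2}\|z\|_2\bigr)=\Omega\bigl(g^{-(D+1)/2}\|z\|_1\bigr).
\end{equation}

We include its short proof. Draw a hyperplane that meets the unit cube from the motion-invariant measure, and let $h$ be one of its sides. It separates $v_i$ from $v_j$ with probability proportional to $\|v_i-v_j\|_2$. Also $z(h)^2=-z(h)z(h^c)$, and $\|v\|_2$ is a constant multiple of $\int_0^\infty(1-e^{-\tau\|v\|_2^2})\tau^{-3/2}\,d\tau$. So for positive constants $c_1,c_2$,
\[
\E\,z(h)^2=-c_1\sum_{i,j}z_iz_j\|v_i-v_j\|_2=c_2\int_0^\infty\sum_{i,j}z_iz_je^{-\tau\|v_i-v_j\|_2^2}\,\tau^{-3/2}\,d\tau.
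\]
The Gaussian kernel matrix is positive semidefinite for every $\tau$. For $\tau\ge Cg^2$ with $C$ large, its off-diagonal row sums are at most $1/2$, so the inner sum is at least $\|z\|_2^2/2$. Integrating over this range gives \eqref{eq.disc}.

Given the final state, choose any frequency vector $\hat f$ of total mass $n$ that agrees with all the estimates up to $\eps n$. If $f$ is the true vector, then $|(\hat f-f)(h)|\le2\eps n$ for every $h$. By \eqref{eq.disc}, $\|\hat f-f\|_1=O(\eps n\,g^{(D+1)/2})$. This is at most $n/2$ for $g=\lfloor c_3\eps^{-2/(D+1)}\rfloor$ with $c_3$ small. Then $k=\Theta(s)$, and Theorem \ref{thm.freq} applies.
\end{proof}

\end{document}
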